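\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,stmaryrd}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}}
{\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{Gaussian fluctuations in the bulk of the KPZ line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

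\begin{abstract}
The KPZ line ensemble $\HH=(\HH_1,\HH_2,\dots)$ is an infinite family of interacting Brownian curves, whose top curve is the narrow wedge solution of the KPZ equation at time $t$. We determine its fluctuations at depth $n\gg t$. We prove that every linear statistic of the curves with index at least $n$ is within total variation distance $O((t/n)^{1/4})$ of a Gaussian variable with explicit variance. For fixed $t$ it follows that $\HH_n(0)$ is asymptotically Gaussian, with variance $(2\pi)^{-1}\sqrt{t/n}\,\log n$, and we show that its mean is $\log((n-1)!/t^{n-1})-\frac{2}{\pi}\sqrt{tn}+O(\log n)$. Previously this curve had been located up to an error $o(n^{3/4+\epsilon})$. We also identify the scaling limit of the fluctuation field: it is the field of circle averages of a three-dimensional Gaussian free field around an axis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{S1}

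\subsection{The KPZ line ensemble}\label{S11}
A Gibbsian line ensemble is a sequence of random continuous curves, whose law does not change when finitely many of them are resampled on a bounded interval by an explicit rule. This paper concerns the \emph{KPZ line ensemble} $\HH=(\HH_k)_{k\geq1}$ of Corwin and Hammond \cite{CH16}, which depends on a parameter $t>0$. Its top curve $\HH_1$ is the narrow wedge solution of the Kardar--Parisi--Zhang equation at time $t$. Its resampling rule uses Brownian bridges reweighted by $\exp(-\sum_k\int e^{\HH_{k+1}-\HH_k}dx)$, so the curves may cross but are penalized for doing so. A precise statement is given in Proposition \ref{Known}. The lower curves also have a direct meaning. By \cite{OW,Nica}, the quantity $\exp(\HH_1+\cdots+\HH_n)$ is, up to an explicit constant, the partition function of $n$ non-intersecting continuum directed polymers.

The zero temperature counterpart of $\HH$ is the parabolic Airy line ensemble \cite{CH14}. Its \emph{bulk}, by which we mean the curves of large index, is well understood because the ensemble is determinantal. The $n$-th curve lies at a height of order $-n^{2/3}$ and has Gaussian fluctuations \cite{Sos,DV}, and the fluctuation field converges to a planar Gaussian free field \cite{DFZ}. No such structure is available for $\HH$, and its bulk was first described only recently, by Dauvergne and Syed \cite{DS}. They showed that the deep curves \emph{rise}, to leading order like $n\log n$, and they located the $n$-th curve up to an error $o(n^{3/4+\epsilon})$. A key step in their work is an integration by parts formula, which yields the identity
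\begin{equation}\label{Force}
\ex\, e^{\HH_{k+1}(x)-\HH_k(x)}=k/t .
\end{equation}
To our knowledge these are the best available results on the bulk. They leave two basic questions open.
\begin{enumerate}
\item What are the size and the law of the fluctuations of $\HH_n$ for large $n$, and around which height do they take place?
\item Does the fluctuation field have a scaling limit, and is this limit the same as for the Airy line ensemble?
\end{enumerate}
We answer both questions for every fixed $t$, and more generally whenever $n/t\to\infty$. The fluctuations turn out to \emph{vanish} as $n$ grows, and they are Gaussian at every scale. The limiting field is different from the one in the Airy case. All of this is derived from one uniform estimate, Theorem \ref{Thm1}.

Our approach is related to the idea behind the tightness theorem of Dimitrov, Fang, Fesser, Serio, Teitler, Wang and Zhu \cite[Section 5.2]{DFF}, which has roots in \cite{CH14,CH16}. If curve $k+1$ stayed far below curve $k$ on a long interval, the Gibbs property would make the top $k$ curves nearly straight there. This is incompatible with their parabolic shape. Thus the curvature of the top of the ensemble controls the curves below it, which in \cite{DFF} gives tightness of each fixed curve.

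When the resampling is replaced by an infinitesimal shift of the top $k$ curves, a similar comparison gives (\ref{Force}): the curvature dictates the mean repulsion across every gap. We take this identity two steps further. First, we show that this repulsion is concentrated. For $k\gg t$ the $k$-th gap is therefore nearly frozen, and the exponential interaction acts as a spring of stiffness $k/t$. Second, we shift the whole ensemble by the Green function of this network of springs. The resulting identity is Stein's characterization of the Gaussian law, up to a small error.

Where \cite{DFF} uses monotone couplings, we use convexity. Log-concavity of the approximations to $\HH$ was exploited earlier by Wu \cite{Wu} to bound the increments of its curves. Two-sided variance bounds for anharmonic crystals go back to Brascamp, Lieb and Lebowitz \cite{BLL}. Integration by parts was combined with Stein's method for $\beta$-ensembles in \cite{LLW}.

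\subsection{Main results}\label{S12}
Throughout, $C,c>0$ and the constants in $O(\cdot)$ are universal. In particular they do not depend on $t$, unless we write $O_t(\cdot)$. For an integrable random variable $Y$ we put $\bar Y=Y-\ex Y$. We remove the parabola by setting
$$h_k(x)=\HH_k(x)+\frac{x^2}{2t}.$$
The process $(h_k(x))_{k\geq 1}$ is stationary in $x$ and its coordinates have finite moments, see Section \ref{S21}. Let $L_0,L_1,\dots$ be the Laguerre polynomials, which are orthonormal for $e^{-u}du$ on $(0,\infty)$ and satisfy $L_j(0)=1$. For $k,l\in\N$ and $x,y\in\R$ define
\begin{equation}\label{DefG}
G(k,x;l,y)=\frac{\sqrt t}{2}\int_0^\infty L_{k-1}(u)L_{l-1}(u)\,e^{-|x-y|\sqrt{u/t}}\,u^{-1/2}e^{-u}\,du .
\end{equation}
A \emph{test measure of depth $n$} is a non-zero finite signed measure $\mu$ with compact support in $\{n,n+1,\dots\}\times\R$. We associate with it
$$F_\mu=\int \bar h_k(x)\,d\mu(k,x),\qquad \sigma_\mu^2=\iint G\,d\mu\,d\mu .$$
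The following is our main result. It is proved in Section \ref{S24}.

\begin{theorem}\label{Thm1}
There is a universal constant $C$ with the following property. Let $t>0$, let $n\geq Ct$ be a positive integer, and let $\mu$ be a test measure of depth $n$. Then
$$\sigma_\mu^2\leq \Var F_\mu\leq\big(1+C\sqrt{t/n}\big)\sigma_\mu^2,\qquad d_{TV}\big(F_\mu/\sigma_\mu,\mathcal N(0,1)\big)\leq C(t/n)^{1/4}.$$
\end{theorem}

\begin{remark}
The error is relative and does not depend on $\mu$. The theorem therefore covers single heights, single gaps and averages over regions of any size. For small $t$ one may take $n=1$. The value $G(1,0;1,0)=\sqrt{\pi t}/2$ agrees with the short time limit of the KPZ equation in \cite{ACQ}. The decay $G(1,0;1,x)\sim t/|x|$ agrees with the covariance asymptotics of Gu and Pu \cite{GP}.
\end{remark}

The next result answers the first question from Section \ref{S11}.

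\begin{theorem}\label{Thm2}
For all $t>0$, $n\in\N$ and $x\in\R$,
\begin{equation}\label{Mean}
\ex h_n(x)-\ex h_1(x)=\log\frac{(n-1)!}{t^{n-1}}-\frac2\pi\sqrt{tn}+O\big(\sqrt t+t\log(2+n/t)\big).
\end{equation}
If $n\to\infty$ and $t/n\to0$, then
\begin{equation}\label{CLT}
\Var h_n(x)\sim\frac{1}{2\pi}\sqrt{\frac tn}\,\log n,\qquad \frac{\bar h_n(x)}{\sqrt{\Var h_n(x)}}\implies\mathcal N(0,1).
\end{equation}
For fixed $t$ and $x$ we have $\bar h_n(x)\to0$ almost surely.
\end{theorem}

We turn to the second question. Let $\Gamma$ be the centered Gaussian generalized field on $(0,\infty)\times\R$ with covariance kernel
\begin{equation}\label{DefK}
K(a,x;b,y)=\frac1{2\pi}\int_0^{2\pi}\frac{d\vartheta}{\big((x-y)^2+4a+4b-8\sqrt{ab}\cos\vartheta\big)^{1/2}} .
\end{equation}

\begin{corollary}\label{Cor1}
Let $N\to\infty$ and let $t=t(N)$ satisfy $t/N\to0$. Then, jointly for any finitely many continuous compactly supported functions $\phi$ on $(0,\infty)\times\R$,
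\begin{equation}\label{Field}
\Big(\frac Nt\Big)^{1/4}\frac1N\sum_{k\geq1}\int_\R\phi(k/N,x)\,\bar h_k\big(\sqrt{tN}\,x\big)\,dx\implies\Gamma(\phi).
\end{equation}
\end{corollary}

\begin{remark}
The kernel $K$ is the average of the inverse distance over two coaxial circles in $\R^3$, with radii $2\sqrt a$ and $2\sqrt b$ and centers at positions $x$ and $y$ on the axis. Thus $\Gamma$ is the field of circle averages of the three-dimensional Gaussian free field. It is log-correlated. With $r=2\sqrt a$, however, its covariance is a Green function of $\partial_x^2+\partial_r^2+r^{-1}\partial_r$ and not of the planar Laplacian.
\end{remark}

Our last result concerns the polymer partition function of \cite{OW,Nica}, which in our notation is $Z_n=\prod_{k=1}^n e^{\HH_k(0)}t^{k-1}/(k-1)!$.

\begin{corollary}\label{Cor2}
Fix $t>0$. As $n\to\infty$,
$$\ex\log Z_n=-\frac{4\sqrt t}{3\pi}n^{3/2}+O_t(n\log n),\qquad \frac{\log Z_n-\ex\log Z_n}{n^{3/4}}\implies\mathcal N\Big(0,\frac{8\sqrt t}{3\pi}\Big).$$
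\end{corollary}

\begin{remark}
We prove no limit theorem for $n=O(t)$ with $t$ large, where the crossover to the Airy line ensemble should occur. We also do not claim that the logarithm in the error of (\ref{Mean}) is necessary.
\end{remark}

Section \ref{S2} sets up notation, states the main technical result, Theorem \ref{Tech}, and derives the above statements from it. Section \ref{S3} establishes the convexity and integration by parts properties of $\HH$. Theorem \ref{Tech} is proved in Section \ref{S4} from three ingredients. The first bounds the gaps and is proved in Section \ref{S5}. The second expresses heights through increments and is proved in Section \ref{S6}. The third is deterministic, and is proved together with the other deterministic facts in Sections \ref{S7} and \ref{S8}.

\section{Line ensembles}\label{S2}
We write $\llbracket a,b\rrbracket=[a,b]\cap\mathbb Z$. The norm of $L^2(\R)$ is $\|\cdot\|$, and $\|Y\|_r=(\ex|Y|^r)^{1/r}$. For $f:\N\times\R\to\R$ we write $f_k=f(k,\cdot)$ and $\nabla f_k=f_{k+1}-f_k$, and a prime denotes the derivative in $x$. We also put
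$$p_k=k/t,\qquad g_k=\nabla h_k=\nabla\HH_k,\qquad \gamma_k=g_k-\log p_k .$$
When the argument of a stationary process is omitted inside an expectation, it is $0$.

\subsection{The Gibbs property and convexity}\label{S21}
The next proposition lists the known facts about $\HH$ that we use.

\begin{proposition}\label{Known}
Fix $t>0$.
\begin{enumerate}
\item \cite[Theorem 2.15]{CH16} Let $m\in\N$ and $a<b$, and condition on $\HH$ outside $\llbracket1,m\rrbracket\times(a,b)$. The law of $\HH_1,\dots,\HH_m$ on $[a,b]$ is then that of independent standard Brownian bridges with the given endpoints, reweighted by $W=\exp(-\sum_{k\leq m}\int_a^be^{g_k}dx)$ and normalized.
\item \cite{Nica,CKNP} The process $x\mapsto(h_k(x))_{k\geq1}$ is stationary, and $h_1$ is ergodic.
\item \cite[Theorem 3.1]{OC} The O'Connell--Yor ensemble $X^N(s)\in\R^N$, $s>0$, is adapted to the filtration of an $N$-dimensional Brownian motion. In its own filtration it is a diffusion with generator $\frac12\Delta+\operatorname{grad}\log\psi\cdot\operatorname{grad}$. Here $\psi>0$ solves $\frac12\Delta\psi=V\psi$ with $V(z)=\sum_{k<N}e^{z_{k+1}-z_k}$, and
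$$\psi(z)=\int\exp\Big(-\sum_{1\leq i\leq j<N}\big(e^{T_{j,i}-T_{j+1,i}}+e^{T_{j+1,i+1}-T_{j,i}}\big)\Big)\prod_{1\leq i\leq j<N}dT_{j,i},\qquad T_{N,i}=z_i .$$
\item \cite{CH16,Nica} There are affine functions $\ell_N$ such that $X^N_k(\sqrt{tN}+x)-\ell_N(x)$ converges weakly to $\HH_k(x)$ in $C(\N\times\R)$, with the topology of uniform convergence on compact sets.
\end{enumerate}
\end{proposition}

Call $A:\N\times\R\to\R$ \emph{elementary} if it has compact support and each $A_k$ has bounded variation. For such $A$ we set $\int A_k\,dh_k=-\int h_k\,dA_k$. The following proposition is proved in Section \ref{S31}. Its second part is in the spirit of \cite{Wu}.

\begin{proposition}\label{Convex}
\leavevmode
\begin{enumerate}
\item Every finite linear combination of the values $h_k(x)$ has a log-concave law.
\item If $A$ is elementary, then $\Var\big(\sum_k\int A_k\,dh_k\big)\leq\sum_k\|A_k\|^2$.
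\item If $B$ is elementary and $u_k\in C^1(\R)$, then
$$\Var\Big(\sum_k\int B_k(x)\,u_k(g_k(x))\,dx\Big)\leq\sum_k\|B_k\|^2\,\ex\big[u_k'(g_k)^2e^{-g_k}\big].$$
\end{enumerate}
\end{proposition}

We will use Borell's lemma \cite{Bor} in the following form. If $Y$ is log-concave and $\pr(|Y|>a)\leq1/4$, then
\begin{equation}\label{Borell}
\pr(|Y|>sa)\leq 3^{-s/2}\qquad\text{for all }s\geq1 .
\end{equation}
In particular, $h_k(x)$ and $F_\mu$ have moments of all orders. By stationarity $\int A_k\,dh_k$ has mean zero.

\subsection{The energy space and integration by parts}\label{S22}

\begin{definition}
For functions on $\N\times\R$ that are locally absolutely continuous in $x$, let
$$\EE(f,\varphi)=\sum_{k\geq1}\int_\R\big(f_k'\varphi_k'+p_k\nabla f_k\nabla\varphi_k\big)\,dx,\qquad\EE(f)=\EE(f,f).$$
We say that $f$ has \emph{finite energy} if $\EE(f)<\infty$. We denote by $\DD$ the space of compactly supported functions on $\N\times\R$ that are smooth in $x$, and by $\mathbb D$ its completion under $\EE$.
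\end{definition}

The next lemma is proved in Section \ref{S7}.

\begin{lemma}\label{Energy}
\leavevmode
\begin{enumerate}
\item $\mathbb D$ is a Hilbert space of finite energy functions, and its reproducing kernel is $G$.
\item If $\varphi$ has finite energy and $T^{-1}\int_0^T\varphi_1\,dx\to0$ as $T\to\infty$, then $\varphi\in\mathbb D$.
\end{enumerate}
\end{lemma}

For a test measure $\mu$ write $\langle\mu,\varphi\rangle=\int\varphi\,d\mu$. By the lemma there is a unique $f_\mu\in\mathbb D$ such that
\begin{equation}\label{Riesz}
\EE(f_\mu,\varphi)=\langle\mu,\varphi\rangle\ \text{ for all }\varphi\in\mathbb D,\qquad\text{and}\qquad \EE(f_\mu)=\sigma_\mu^2>0.
\end{equation}
For $f\in\DD$ define the random variable
\begin{equation}\label{DefM}
M(f)=\sum_k\int f_k'\,dh_k+\sum_k\int(e^{g_k}-p_k)\nabla f_k\,dx .
\end{equation}
Informally, $M(f)$ is the first order cost of shifting the ensemble by $f$. The following proposition is a form of the integration by parts formula of \cite{DS}. We include a proof in Section \ref{S32}.

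\begin{proposition}\label{IBP}
We have $\ex e^{\gamma_k}=1$ for all $k$. The map $M$ extends to a linear isometry from $\mathbb D$ into $L^2(\pr)$. If $f\in\mathbb D$, $\mu$ is a test measure, and $u\in C^1(\R)$ is such that $u$ and $u'$ grow at most polynomially, then
\begin{equation}\label{IBPeq}
\ex\big[M(f)\,u(F_\mu)\big]=\langle\mu,f\rangle\,\ex\,u'(F_\mu).
\end{equation}
\end{proposition}

\subsection{Main technical result}\label{S23}
We first record the bound on the gaps, which is proved in Section \ref{S5}.

\begin{proposition}\label{Gaps}
Let $\theta_k=\max\big((t/k)^{1/2},(t/k)^{1/4}\big)$. Then $\ex\exp(c|\gamma_k|/\theta_k)\leq C$ for all $t>0$ and $k\in\N$.
\end{proposition}

From now on we fix a universal $C_0\geq1$ with $C_0^{-1/4}\leq c/4$, where $c$ is as in Proposition \ref{Gaps}. It follows that
\begin{equation}\label{Moments}
\ex\big[|\gamma_k|^je^{2|\gamma_k|}\big]\leq C(t/k)^{j/4}\qquad\text{for }k>C_0t\text{ and }j\in\{0,2,4\}.
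\end{equation}
The main technical result is proved in Section \ref{S4}.

\begin{theorem}\label{Tech}
Let $n\geq4C_0t$ and let $\mu$ be a test measure of depth $n$. Then $R_\mu=F_\mu-M(f_\mu)$ satisfies
$$\ex R_\mu^2\leq C\sqrt{t/n}\;\sigma_\mu^2 .$$
\end{theorem}

\begin{remark}
If the interaction were exactly quadratic, $R_\mu$ would vanish, and (\ref{IBPeq}) would say that $F_\mu$ is Gaussian with variance $\sigma_\mu^2$. Theorem \ref{Tech} bounds the total effect of the anharmonic terms. This includes the effect of the first $O(t)$ curves, for which the quadratic approximation is not accurate.
\end{remark}

\subsection{Proofs of the main results}\label{S24}
We need the following facts about $G$. They are proved in Section \ref{S8}.

\begin{lemma}\label{Asymp}
\leavevmode
\begin{enumerate}
\item If $\mu=\delta_{(n,x)}$, then $\sigma_\mu^2=\frac1{2\pi}\sqrt{t/n}\,(\log n+O(1))$.
\item If $\mu=\delta_{(k+1,0)}-\delta_{(k,0)}$, then $\sigma_\mu^2=\frac2\pi\sqrt{t/k}+O(\sqrt t\,k^{-3/2})$.
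\item If $\mu=\sum_{k\leq n}\delta_{(k,0)}$, then $\sigma_\mu^2\sim\frac{8}{3\pi}\sqrt t\,n^{3/2}$ as $n\to\infty$.
\item If $F_{\mu_N}$ is the left side of (\ref{Field}), then $\sigma_{\mu_N}^2\to\Var\Gamma(\phi)$ as $N\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Thm1}]
We drop the subscript $\mu$. By Proposition \ref{IBP} and (\ref{Riesz}) we have $\ex[M(f)F]=\sigma^2=\ex M(f)^2$. Hence $R$ is orthogonal to $M(f)$ and
$$\Var F=\sigma^2+\ex R^2 .$$
The variance bounds now follow from Theorem \ref{Tech}.

Let $Y=F/\sigma$, let $\xi$ be a standard Gaussian, and let $w:\R\to[0,1]$ be continuous. Stein's equation $u'(y)-yu(y)=w(y)-\ex w(\xi)$ has a $C^1$ solution with $|u|\leq\sqrt{\pi/2}$ and $|u'|\leq2$, see \cite[Lemma 2.4]{CGS}. By (\ref{IBPeq}) we have $\ex[M(f)u(Y)]=\sigma\,\ex u'(Y)$. Therefore
$$|\ex w(Y)-\ex w(\xi)|=\big|\ex[u'(Y)-Yu(Y)]\big|=\sigma^{-1}\big|\ex[Ru(Y)]\big|\leq C(t/n)^{1/4}.$$
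The supremum of the left side over $w$ is the total variation distance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
There are two steps.

\step{1} Here we prove (\ref{Mean}). Suppose first that $k\geq4C_0t$, and take $\mu=\delta_{(k+1,0)}-\delta_{(k,0)}$, so that $F=\bar\gamma_k(0)$. Lemma \ref{Asymp}(2) gives $\sigma^2=O(\sqrt{t/k})$, so Theorem \ref{Tech} gives $\ex R^2=O(t/k)$. Consequently $\ex F^2=\sigma^2+O(t/k)$. By (\ref{Moments}) we have $\ex[F^4e^{|F|}]=O(t/k)$. Taking $u(y)=y^2$ in (\ref{IBPeq}) shows that $\ex[M(f)F^2]=0$, and so
$$|\ex F^3|=|\ex[RF^2]|\leq\|R\|_2\|F\|_4^2=O(t/k).$$
Taylor's formula yields $\ex e^F=1+\sigma^2/2+O(t/k)$. Since $\ex e^{\gamma_k}=1$, we obtain
$$\ex\gamma_k=-\log\ex e^F=-\frac1\pi\sqrt{t/k}+O\big(t/k+\sqrt t\,k^{-3/2}\big).$$
For $k<4C_0t$, Proposition \ref{Gaps} gives $\ex\gamma_k=O(\sqrt{t/k})$, and the sum of $\sqrt{t/k}$ over these $k$ is $O(t)$. We now use
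$$\ex h_n-\ex h_1=\sum_{k<n}\big(\log(k/t)+\ex\gamma_k\big)$$
together with $\sum_{k<n}k^{-1/2}=2\sqrt n+O(1)$. This proves (\ref{Mean}).

\step{2} The statements in (\ref{CLT}) follow from Theorem \ref{Thm1} and Lemma \ref{Asymp}(1). For fixed $t$ the variable $\bar h_n(x)$ is log-concave with variance $O_t(n^{-1/2}\log n)$. By (\ref{Borell}) the probabilities $\pr(|\bar h_n(x)|>n^{-1/5})$ are summable, and the Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor1}]
By linearity it is enough to consider one function $\phi$. The depth of $\mu_N$ is at least a fixed positive multiple of $N$. The claim follows from Theorem \ref{Thm1} and Lemma \ref{Asymp}(4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor2}]
The formula for the mean follows by summing (\ref{Mean}). Fix a large integer $r$ and write $\log Z_n-\ex\log Z_n=F_{\mu'}+F_{\mu''}$, where $\mu'=\sum_{k<r}\delta_{(k,0)}$ and $\mu''=\sum_{r\leq k\leq n}\delta_{(k,0)}$. The first term does not depend on $n$. Lemma \ref{Asymp}(3) and the triangle inequality give $\sigma_{\mu''}^2\sim\frac8{3\pi}\sqrt t\,n^{3/2}$. By Theorem \ref{Thm1}, the variable $F_{\mu''}/\sigma_{\mu''}$ is within total variation distance $C(t/r)^{1/4}$ of a standard Gaussian. We conclude by letting $n\to\infty$ and then $r\to\infty$.
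\end{proof}

\section{Properties of the KPZ line ensemble}\label{S3}

\subsection{Proof of Proposition \ref{Convex}}\label{S31}
Call a law on $C(\llbracket1,m\rrbracket\times[a,b])$ \emph{good} if the analogues of (1)--(3) hold for it. In (3) we require for now that each $u_k'$ has compact support, and we read the right side as $\sum_k\int B_k^2\,\ex[u_k'(g_k(x))^2e^{-g_k(x)}]\,dx$.

Weak limits of good laws are good. Indeed, log-concavity is preserved by weak limits, the variance is lower semicontinuous, and the functionals in (3) are bounded and continuous. Goodness is also preserved when the same deterministic continuous function is added to all curves. We proceed in three steps.

\step{1} Let $0<s<a<b<T$, $N\geq m$ and $z\in\R^N$. Let $\nu_{s,z}$ be the law on $[s,T]$ of the diffusion in Proposition \ref{Known}(3), started from $z$ at time $s$. In this step we show that its restriction to $\llbracket1,m\rrbracket\times[a,b]$ is good.

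By Girsanov's theorem, $\nu_{s,z}$ is the law of a Brownian motion $X$ reweighted by
$$\psi(z)^{-1}\psi(X(T))\exp\Big(-\int_s^TV(X(r))\,dr\Big).$$
The function $\psi$ is smooth, and it is log-concave by Pr\'ekopa's theorem. Divide $[s,T]$ into intervals of length $\epsilon$, and replace the integral in the weight by a Riemann sum. Under the new weight the values $X^j=X(s+j\epsilon)$, $j\geq1$, have a density $e^{-U}$. The Hessian of $U$ satisfies
\begin{equation}\label{Hess}
U''(v,v)\geq\frac1\epsilon\sum_{j}|v^j-v^{j-1}|^2+\epsilon\sum_{j}\sum_{k<N}e^{\nabla X^j_k}(\nabla v^j_k)^2,\qquad v^0=0.
\end{equation}
In particular this law is log-concave, which gives (1) for the linearly interpolated path.

The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL} states that
$$\Var\Phi\leq\ex\,\sup_{v\neq0}\frac{(\partial_v\Phi)^2}{U''(v,v)}$$
for $C^1$ functions $\Phi$ of finite variance. By the Cauchy--Schwarz inequality, the first sum in (\ref{Hess}) gives (2) for the interpolated path. The second sum gives (3) with the integrals replaced by Riemann sums. Being log-concave, $\psi$ grows at most exponentially, so $\psi(X(T))$ is integrable under Wiener measure. We may therefore let $\epsilon\to0$ by dominated convergence.

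\step{2} Given $(X^N(r))_{r\leq s}$, the law of $X^N$ on $[s,T]$ is $\nu_{s,X^N(s)}$. As $s\downarrow0$ the conditioning $\sigma$-algebras decrease to a trivial one, by Blumenthal's law. By reverse martingale convergence, along a sequence $s\downarrow0$ the conditional laws on $[a,b]$ almost surely converge weakly to the law of $X^N$. Hence the law of $X^N$ is good on every window. By Proposition \ref{Known}(4), so are the laws of $\HH$ and of $h$.

\step{3} It remains to allow general $u_k$ in (3). Multiply $u_k'$ by cutoffs $0\leq\chi_r\leq1$ that equal $1$ on $[-r,r]$, keeping $u_k(0)$ fixed. This does not increase the right side of (3). Since the curves are locally bounded, the functional on the left is almost surely unchanged for large $r$. Lower semicontinuity of the variance finishes the proof.\qed

\subsection{Proof of Proposition \ref{IBP}}\label{S32}
Let $f\in\DD$ be supported in $\llbracket1,m\rrbracket\times(a,b)$, and let $\mathcal F$ be the $\sigma$-algebra generated by $\HH$ outside this set. Write $\partial_f$ for the derivative in the direction $f$. For independent Brownian bridges the Cameron--Martin formula gives
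$$\ex_{free}[\partial_f\Psi]=\ex_{free}\Big[\Psi\sum_k\int f_k'\,d\HH_k\Big].$$
We apply this to $\Psi=\Phi W$, where $W$ is as in Proposition \ref{Known}(1) and $\Phi$ is one of $1$, $u(F_\mu)$ and $M(f)$. The differentiation is justified by dominated convergence, because $y^je^{-\kappa y}$ is bounded on $[0,\infty)$ for all $j\geq0$ and $\kappa>0$. We have $\partial_fW=-W\sum_k\int e^{g_k}\nabla f_k\,dx$. The parabola contributes
$$\sum_k\int f_k'\,d\HH_k-\sum_k\int f_k'\,dh_k=\frac1t\sum_k\int f_k\,dx=-\sum_kp_k\int\nabla f_k\,dx .$$
Together these give
\begin{equation}\label{CondIBP}
\ex[\partial_f\Phi\mid\mathcal F]=\ex[\Phi\,M(f)\mid\mathcal F].
\end{equation}

First take $\Phi=1$ and shift the top $k$ curves. That is, let $f_j=\chi\geq0$ for $j\leq k$ and $f_j=0$ for $j>k$. Then (\ref{CondIBP}) reads
$$\ex\Big[\int\chi e^{g_k}dx\;\Big|\;\mathcal F\Big]=p_k\int\chi\,dx+\ex\Big[\sum_{j\leq k}\int\chi'\,dh_j\;\Big|\;\mathcal F\Big].$$
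The last term is integrable and has mean zero. Hence $\ex e^{g_k}=p_k$, which is (\ref{Force}).

Next take $\Phi=M(f)$. Since $\partial_fM(f)=\sum_k\int((f_k')^2+e^{g_k}(\nabla f_k)^2)\,dx$, we obtain $\ex M(f)^2=\EE(f)$. Thus $M$ extends to an isometry on $\mathbb D$. Finally, $\Phi=u(F_\mu)$ gives (\ref{IBPeq}) for $f\in\DD$, and both sides of (\ref{IBPeq}) are continuous in $f\in\mathbb D$.\qed

\section{Proof of Theorem \ref{Tech}}\label{S4}

\subsection{Preliminary results}\label{S41}
Put $q=\lfloor C_0t\rfloor$, which may be zero. For elementary $A$ and $B$ define the centered variables
$$I(A)=\sum_k\int A_k\,dh_k,\qquad J(B)=\sum_k\int B_k\,\bar g_k\,dx,\qquad\tilde J(B)=\sum_k\int B_k\,(e^{\gamma_k}-1)\,dx .$$
Propositions \ref{Convex} and \ref{IBP} give
\begin{equation}\label{BoundI}
\|I(A)\|_2^2\leq\sum_k\|A_k\|^2,\qquad\|\tilde J(B)\|_2^2\leq\sum_k\frac{\|B_k\|^2}{p_k}.
\end{equation}
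Suppose in addition that $B_k=0$ for $k\leq q$. Apply Proposition \ref{Convex}(3) with $u_k(y)=y$ and with $u_k(y)=y-e^y/p_k$. Using (\ref{Moments}) and $(1-e^{y})^2e^{-y}\leq y^2e^{|y|}$, we get
\begin{equation}\label{BoundJ}
\|J(B)\|_2^2\leq C\sum_{k>q}\frac{\|B_k\|^2}{p_k},\qquad\|J(B)-\tilde J(B)\|_2^2\leq C\sum_{k>q}\sqrt{\frac tk}\,\frac{\|B_k\|^2}{p_k}.
\end{equation}
We extend $I$, $J$ and $\tilde J$ by continuity to all $A$ and $B$ for which the right sides are finite, and we keep the integral notation. By continuity,
\begin{equation}\label{MIJ}
M(f)=I(f')+\tilde J(p\nabla f)\qquad\text{for all }f\in\mathbb D .
\end{equation}

Besides Proposition \ref{Gaps}, which has already entered through (\ref{BoundJ}), we need two lemmas. They are proved in Sections \ref{S6} and \ref{S7}, respectively.

\begin{lemma}\label{Rep}
Let $\mu$ be a test measure of depth $q+1$, let $f=f_\mu$, and let $S=\sum_{k\leq q}f_k'$. Then almost surely
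$$F_\mu=I(f'\mathbf 1_{k>q})+J(p\nabla f\,\mathbf 1_{k>q})+\int S\,dh_{q+1}.$$
\end{lemma}

\begin{lemma}\label{Harm}
Suppose that $f$ has finite energy, and that $\EE(f,\varphi)=0$ for all $\varphi\in\DD$ that vanish on the lines $k\geq n$. Then $\|f_j'\|$ is non-decreasing for $j\in\llbracket1,n\rrbracket$, and $\|\nabla f_j\|$ is non-decreasing for $j\in\llbracket1,n-1\rrbracket$. Moreover, in the sense of distributions,
\begin{equation}\label{Flux}
\Big(\sum_{k\leq j}f_k'\Big)'=-p_j\nabla f_j\qquad\text{for }j<n .
\end{equation}
\end{lemma}

\subsection{Proof of Theorem \ref{Tech}}\label{S42}
Write $f=f_\mu$ and $\sigma=\sigma_\mu$, and put $d_k=\|f_k'\|^2$ and $e_k=p_k\|\nabla f_k\|^2$. Then $\sum_k(d_k+e_k)=\sigma^2$. Note that $n>q$ and $n\geq4q$. Lemma \ref{Rep} and (\ref{MIJ}) give $R_\mu=T_1-T_2-T_3+T_4$, where
$$T_1=(J-\tilde J)(p\nabla f\,\mathbf 1_{k>q}),\quad T_2=I(f'\mathbf 1_{k\leq q}),\quad T_3=\tilde J(p\nabla f\,\mathbf 1_{k\leq q}),\quad T_4=\int S\,dh_{q+1}.$$
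By (\ref{Riesz}), Lemma \ref{Harm} applies to $f$. Hence $d_1\leq\cdots\leq d_n$ and $e_1\leq\cdots\leq e_{n-1}$. We bound the four terms in three steps.

\step{1} For $n\geq2$, Chebyshev's sum inequality gives
$$\sum_{k<n}k^{-1/2}e_k\leq\frac1{n-1}\sum_{k<n}k^{-1/2}\cdot\sum_{k<n}e_k\leq\frac{3}{\sqrt n}\sum_{k<n}e_k .$$
It follows that $\sum_kk^{-1/2}e_k\leq3n^{-1/2}\sigma^2$ for every $n\geq1$. By (\ref{BoundJ}) we get $\|T_1\|_2^2\leq C\sqrt{t/n}\,\sigma^2$. If $q=0$ the other three terms vanish, so from now on we assume that $q\geq1$.

\step{2} The monotonicity of $d_k$ and $e_k$ also gives
\begin{equation}\label{TopEnergy}
\sum_{k\leq q}d_k\leq\frac qn\sigma^2,\qquad\sum_{k\leq q}e_k\leq qe_q\leq\frac{q}{n-q}\sigma^2 .
\end{equation}
By (\ref{BoundI}) we conclude that $\|T_2\|_2^2+\|T_3\|_2^2\leq C(q/n)\sigma^2$.

\step{3} To bound $T_4$ we spread it over the next $q$ curves, using the identity
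$$h_{q+1}=\frac1q\sum_{j=q+1}^{2q}h_j-\sum_{j=q+1}^{2q-1}\frac{2q-j}{q}\,g_j .$$
If $S$ is smooth and compactly supported, this identity gives $\int S\,dh_{q+1}=I(A)+J(B)$. Here $A_j=S/q$ and $B_j=\frac{2q-j}qS'$ for $j\in\llbracket q+1,2q\rrbracket$, and $A_j=B_j=0$ otherwise. By (\ref{BoundI}) and (\ref{BoundJ}) the formula extends to all $S\in H^1(\R)$.

Our $S$ lies in $H^1(\R)$, because $S'=-p_q\nabla f_q$ by (\ref{Flux}). Moreover $\|S\|^2\leq q\sum_{k\leq q}d_k$ and $\|S'\|^2=p_qe_q$. Therefore
$$\|T_4\|_2^2\leq\frac{2\|S\|^2}{q}+\frac{Cq\|S'\|^2}{p_q}\leq2\sum_{k\leq q}d_k+Cqe_q\leq C\frac qn\sigma^2,$$
where the last inequality is (\ref{TopEnergy}). Since $q/n\leq C_0t/n\leq C\sqrt{t/n}$, the theorem follows.\qed

\section{Bounding the gaps}\label{S5}
In this section we prove Proposition \ref{Gaps}. The argument is similar in outline to \cite[Section 5.2]{DFF}. We first show that curve $k+1$ cannot stay far from its expected position relative to curve $k$ throughout an interval. We then pass from the interval to a single point. Put $\delta=40\theta_k^2$ and $\eta=\min(1,p_k^{-1/4})$. Then $\eta\leq\theta_k$ and $p_k\delta=40\eta^{-2}$.

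\step{1} Let $Y=\delta^{-1}\int_0^\delta e^{\gamma_k(x)}dx$. By Proposition \ref{IBP} we have $\ex Y=1$. Proposition \ref{Convex}(3) with $u_k(y)=e^y/p_k$ gives
$$\Var Y\leq\frac{\ex e^{\gamma_k}}{\delta p_k}=\frac{\eta^2}{40}.$$
By Chebyshev's inequality, $|Y-1|\leq\eta/2$ with probability at least $9/10$. On this event $|\log Y|\leq\eta$. Since $\gamma_k$ is continuous, it takes the value $\log Y$ somewhere in $[0,\delta]$. Hence
\begin{equation}\label{Somewhere}
\pr\Big(\min_{x\in[0,\delta]}|\gamma_k(x)|\leq\theta_k\Big)\geq\frac9{10}.
\end{equation}

\step{2} By Proposition \ref{Convex}, the increment $\gamma_k(x)-\gamma_k(y)$ is centered and log-concave, with variance at most $2|x-y|$. By (\ref{Borell}) its fourth moment is at most $C|x-y|^2$. Kolmogorov's continuity estimate then gives
$$\ex\max_{x\in[0,\delta]}|\gamma_k(x)-\gamma_k(0)|\leq C\sqrt\delta\leq C'\theta_k .$$
Combining this with Markov's inequality and (\ref{Somewhere}), we find that $\pr(|\gamma_k(0)|>C\theta_k)\leq1/5$ for a universal $C$. As $\gamma_k(0)$ is log-concave, the proposition follows from (\ref{Borell}).\qed

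\section{Recovering the heights from the increments}\label{S6}
In this section we prove Lemma \ref{Rep}. The estimates of Section \ref{S41} only involve differences of heights, so they cannot detect a common random shift of all curves. Such a shift is excluded by the ergodicity of the top curve.

\step{1} We first show that
\begin{equation}\label{Erg}
\frac1T\int_0^T\bar h_{q+1}(x)\,dx\to0\quad\text{in }L^2(\pr)\text{ as }T\to\infty .
\end{equation}
We have $\bar h_{q+1}=\bar h_1+\sum_{k\leq q}\bar g_k$. The average of $\bar h_1$ tends to zero by Proposition \ref{Known}(2) and the mean ergodic theorem.

Given $k$ and $\epsilon>0$, choose $u\in C^1(\R)$ such that $u'$ has compact support and $\|u(g_k)-g_k\|_2\leq\epsilon$. By Proposition \ref{Convex}(3), the variance of $T^{-1}\int_0^Tu(g_k)\,dx$ tends to zero. By stationarity, this average is within $\epsilon$ in $L^2(\pr)$ of $T^{-1}\int_0^Tg_k\,dx$. As $\epsilon$ is arbitrary, (\ref{Erg}) follows.

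\step{2} Let $Y\in L^2(\pr)$ be arbitrary, and define the continuous deterministic function
$$\varphi_k(x)=\ex\big[Y\,\bar h_{\max(k,q+1)}(x)\big].$$
We claim that $\varphi\in\mathbb D$. For $A,B\in\DD$ supported on the lines $k>q$, Fubini's theorem gives
\begin{equation}\label{Dual}
\ex[Y\,I(A)]=\sum_k\int A_k\varphi_k'\,dx,\qquad\ex[Y\,J(B)]=\sum_k\int B_k\nabla\varphi_k\,dx ,
\end{equation}
where $\varphi_k'$ is a distributional derivative. By (\ref{BoundI}), (\ref{BoundJ}) and duality,
$$\sum_{k>q}\|\varphi_k'\|^2\leq\ex Y^2,\qquad\sum_{k>q}p_k\|\nabla\varphi_k\|^2\leq C\,\ex Y^2 .$$
For $k\leq q$ we have $\varphi_k=\varphi_{q+1}$. Thus $\varphi$ has finite energy, and (\ref{Dual}) extends by continuity to the full domains of $I$ and $J$ on the lines $k>q$. By (\ref{Erg}) we have $T^{-1}\int_0^T\varphi_1\,dx\to0$. The claim now follows from Lemma \ref{Energy}(2).

\step{3} Since $\mu$ is supported on the lines $k>q$, we have $\ex[YF_\mu]=\langle\mu,\varphi\rangle$. By (\ref{Riesz}) and Step 2 this equals
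$$\EE(f,\varphi)=\sum_{k>q}\int\big(f_k'\varphi_k'+p_k\nabla f_k\nabla\varphi_k\big)\,dx+\int S\,\varphi_{q+1}'\,dx .$$
By (\ref{Dual}), the last expression is the expectation of $Y$ times the right side of the identity in Lemma \ref{Rep}. As $Y$ was arbitrary, the lemma is proved.\qed

\section{Appendix A}\label{S7}
In this section we prove Lemmas \ref{Harm} and \ref{Energy}.

\subsection{Proof of Lemma \ref{Harm}}
Fix $j<n$ and $\chi\in C_c^\infty(\R)$. Testing against the function that equals $\chi$ on the lines $k\leq j$ and vanishes on the others gives (\ref{Flux}). Let $v_k(\omega)$ be the Fourier transform of $f_k'\in L^2(\R)$. Differentiating (\ref{Flux}) and taking Fourier transforms, we find that for almost every $\omega$,
$$v_{j+1}=v_j+\frac{\omega^2}{p_j}\sum_{k\leq j}v_k\qquad\text{for }j<n .$$
By induction $v_j=w_jv_1$, where $1=w_1(\omega)\leq w_2(\omega)\leq\cdots\leq w_n(\omega)$. By Plancherel's theorem $\|f_j'\|$ is non-decreasing. By (\ref{Flux}), the Fourier transform of $\nabla f_j$ has modulus $t|\omega||v_1|\cdot j^{-1}\sum_{k\leq j}w_k$, which is also non-decreasing in $j$.\qed

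\subsection{Proof of Lemma \ref{Energy}}
We prove the two parts in turn.

\step{1} For $f\in\DD$ put $\tilde f(u,x)=\sum_kf_k(x)L_{k-1}(u)$, and write $\kappa=\sqrt{u/t}$. Orthonormality and the recurrence $uL_j=-(j+1)L_{j+1}+(2j+1)L_j-jL_{j-1}$ give
$$\EE(f)=\int_0^\infty\int_\R\big((\partial_x\tilde f)^2+\kappa^2\tilde f^2\big)\,dx\,e^{-u}du .$$
Let $\mathcal V$ be the Hilbert space of all functions of $(u,x)$ for which the right side is finite. Polynomials are dense in $L^2((1+u)e^{-u}du)$, so the image of $\DD$ is dense in $\mathcal V$. Thus $\mathbb D$ is isometric to $\mathcal V$.

The reproducing kernel of the form $\int((\chi')^2+\kappa^2\chi^2)\,dx$ is $e^{-\kappa|x-y|}/(2\kappa)$. It follows that $f_l(y)=\int\tilde f(u,y)L_{l-1}(u)e^{-u}du$ is the inner product of $\tilde f$ with
$$(u,x)\mapsto L_{l-1}(u)\,\frac{e^{-\kappa|x-y|}}{2\kappa}.$$
These functions lie in $\mathcal V$, and their inner products are given by (\ref{DefG}). In particular $\sup_y|f_l(y)|^2\leq G(l,0;l,0)\,\EE(f)$. A Cauchy sequence in $\DD$ therefore converges uniformly on each line, and the limit has finite energy and determines the element of $\mathbb D$. This proves (1). It also shows that elements of $\mathbb D$ tend to zero at infinity on each line.

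\step{2} Let $\varphi$ be as in (2). By the Riesz representation theorem there is $\varphi^0\in\mathbb D$ such that $w=\varphi-\varphi^0$ is $\EE$-orthogonal to $\DD$. Lemma \ref{Harm} applies to $w$ for every $n$, so both $\|w_j'\|$ and $\|\nabla w_j\|$ are non-decreasing in $j\in\N$. Since $w$ has finite energy, they all vanish, and $w$ is constant. The averages of $\varphi_1$ and $\varphi_1^0$ over $[0,T]$ both tend to zero, so this constant is zero.\qed

\section{Appendix B}\label{S8}
In this section we prove Lemma \ref{Asymp}. The classical facts about Laguerre polynomials that we use can be found in \cite[Section 5.1 and Theorem 8.1.3]{Sze}.

\subsection{Proof of parts (1)--(3)}
Let $\alpha_j$ be the coefficient of $z^j$ in $(1-z)^{-1/2}$, so that $\alpha_j=(\pi j)^{-1/2}(1+O(1/j))$ for $j\geq1$. Comparing generating functions gives $L_m=\sum_{j\leq m}\alpha_{m-j}L_j^{(-1/2)}$. The polynomials $L_j^{(-1/2)}$ are orthogonal for $u^{-1/2}e^{-u}du$, with squared norms $\sqrt\pi\,\alpha_j$. Hence the variances in (1), (2) and (3) equal $\sqrt{\pi t}/2$ times, respectively,
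$$\sum_{i\leq n-1}\alpha_i^2\,\alpha_{n-1-i},\qquad\sum_{i\leq k}\beta_i^2\,\alpha_{k-i},\qquad\sum_{i\leq n-1}s_i^2\,\alpha_{n-1-i}.$$
Here $\beta_i$ and $s_i$ are the coefficients of $(1-z)^{1/2}$ and $(1-z)^{-3/2}$. We use that $\alpha_{m-i}=\alpha_m(1+O(i/m))$ for $i\leq m/2$, and that $\sum_{j\leq m}\alpha_j=O(\sqrt m)$ for $m\geq1$.

In the first sum, put $m=n-1$ and assume $m\geq1$, the case $n=1$ being trivial. The terms with $i>m/2$ contribute $O(m^{-1/2})$. Since $\alpha_i^2=(\pi i)^{-1}+O(i^{-2})$, the other terms contribute $\alpha_m(\pi^{-1}\log m+O(1))$. This gives (1).

In the second sum we have $\beta_i^2=O((1+i)^{-3})$, and Parseval's identity gives
$$\sum_{i\geq0}\beta_i^2=\frac1{2\pi}\int_0^{2\pi}|1-e^{\mathrm i\vartheta}|\,d\vartheta=\frac4\pi .$$
The same splitting shows that the sum equals $\frac4\pi\alpha_k+O(k^{-3/2})$, which gives (2).

In the third sum we have $s_i^2\sim4i/\pi$. The sum is therefore asymptotic to
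$$\frac4\pi\int_0^n\frac{n-y}{\sqrt{\pi y}}\,dy=\frac{16}{3}\pi^{-3/2}n^{3/2},$$
which gives (3).\qed

\subsection{Proof of part (4)}
Substituting $u=s^2/N$ in (\ref{DefG}), we obtain
$$\sigma_{\mu_N}^2=\int_0^\infty Q_N(s)\,ds,\qquad Q_N(s)=\iint\phi_N(s,x)\phi_N(s,y)e^{-s|x-y|}\,dx\,dy\geq0,$$
where
$$\phi_N(s,x)=e^{-s^2/2N}\,\frac1N\sum_k\phi(k/N,x)L_{k-1}(s^2/N).$$
By the Mehler--Heine formula, $\phi_N(s,x)$ converges uniformly on compact sets to $\int\phi(a,x)J_0(2s\sqrt a)\,da$, where $J_0$ is the Bessel function. Orthonormality gives
$$\int_0^\infty2s\,\|\phi_N(s,\cdot)\|^2\,ds=\frac1N\sum_k\|\phi(k/N,\cdot)\|^2,$$
which is bounded in $N$. Since $Q_N(s)\leq2s^{-1}\|\phi_N(s,\cdot)\|^2$, the integral of $Q_N$ over $[r,\infty)$ is at most a constant times $r^{-2}$, uniformly in $N$. We may thus pass to the limit under the integral. The limit is the integral of $\phi(a,x)\phi(b,y)$ against the kernel
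\begin{equation}\label{Bessel}
\int_0^\infty J_0(2s\sqrt a)\,J_0(2s\sqrt b)\,e^{-s|x-y|}\,ds .
\end{equation}
Fubini's theorem applies here because $|J_0(y)|\leq Cy^{-1/2}$ and $a,b$ are bounded away from zero.

Finally, recall the formulas
$$J_0(r)J_0(r')=\frac1{2\pi}\int_0^{2\pi}J_0\big(\sqrt{r^2+r'^2-2rr'\cos\vartheta}\big)\,d\vartheta,\qquad\int_0^\infty J_0(\rho s)e^{-sz}ds=\frac1{\sqrt{\rho^2+z^2}},$$
the second of which holds for $z>0$. They show that (\ref{Bessel}) equals $K(a,x;b,y)$ for $x\neq y$.\qed

\end{document}
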